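\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\nW}[1]{\left\lVert #1 \right\rVert_{L^1_W}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\RR{\mathcal{R}}
\def\bb{\mathfrak{b}}
\def\dist{\operatorname{dist}}
\def\div{\operatorname{div}}

\begin{document}

\title[Monotone schemes for Bellman equations]{On the rate of convergence of monotone schemes for uniformly elliptic Bellman equations}
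\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study monotone finite-difference approximations of the Dirichlet problem for uniformly elliptic Bellman equations. We prove that the standard schemes converge at the optimal rate $h^\sigma$ when the coefficients are of class $C^\sigma$, $0<\sigma<2$, and at the rate $h^2\log(1/h)$ when they are of class $C^{1,1}$. The set of controls is arbitrary, and the solution is not assumed to be smoother than the Evans--Krylov theory provides. The proof measures the truncation error in a norm weighted by a non-negative adjoint solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}\label{sec:intro}

Monotone schemes for fully nonlinear elliptic equations converge under very general hypotheses \cite{BS}, \cite{KT}, \cite{KD}. It has been much harder to find out how fast they converge. The first rates for second order Bellman equations are due to Krylov \cite{K2,K3}, and they were improved in a series of works: \cite{BJ1,BJ2} (general monotone schemes); \cite{K4} (order $h^{1/2}$ for Lipschitz coefficients); and \cite{DK} (coefficients independent of $x$). These papers allow the equation to degenerate. For uniformly elliptic Bellman equations in smooth domains, Krylov \cite{K5} obtained the order $h^{2/3}$, and to our knowledge this has remained the best explicit exponent for general variable coefficients. Without convexity, algebraic rates with a small, non-explicit exponent were found in \cite{CSo} and \cite{K6}.

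The usual central difference scheme, however, is consistent of order $h^2$. The question has been whether a uniformly elliptic Bellman equation is actually solved with the accuracy that consistency suggests. In this paper we show that it is, up to one logarithm at the endpoint.

The obstacle is regularity. The solution is known to be $C^{2,\beta}$ only for a small $\beta>0$ \cite{Ev1}, \cite{K1}, \cite{Sa}, so that the truncation error is only known to be $O(h^\beta)$ in the maximum norm. Differentiating the equation leads to non-divergence operators with merely measurable coefficients, for which even $W^{1,1}$ estimates may fail \cite{LST}.

We get around this with an idea taken from the work of Escauriaza, Hidalgo-Palencia and Hofmann on the Kato problem \cite{EHH}, which builds on \cite{B} and \cite{E}. There, a non-divergence operator $L$ is studied in a space weighted by a non-negative solution of $L^*W=0$. In that space one can integrate by parts without differentiating the coefficients, and then split the solution scale by scale with an approximate identity. We do the same for the discrete operator obtained by inserting an arbitrary, possibly very discontinuous, feedback control in the scheme. It turns out that in the weighted norm the solution behaves almost as if it had four derivatives.

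We now describe the setting. Let $\Omega\subset\R^n$ be a bounded $C^3$ domain. We consider
\begin{equation}\label{bellman}
\sup_{\alpha}\,\big(L^\alpha u-f^\alpha\big)=0 \quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega,
\end{equation}
where $\alpha$ runs over an arbitrary non-empty set of controls, and
\[
L^\alpha u=-\sum_{i,j=1}^n a^\alpha_{ij}D_iD_ju-b^\alpha\cdot\nabla u+c^\alpha u .
\]
Fix $0<\sigma\le2$. We write $C^\sigma$ for $C^{0,\sigma}$ if $\sigma\le 1$, and for $C^{1,\sigma-1}$ if $\sigma>1$. In particular, $\sigma=1$ is the Lipschitz case. The matrices $A^\alpha=(a^\alpha_{ij})$ are real and symmetric, and for some $0<\lambda\le\Lambda$,
\begin{equation}\label{hyp}
\lambda I\le A^\alpha\le\Lambda I,\qquad c^\alpha\ge0,\qquad
\norm{(A^\alpha,b^\alpha,c^\alpha,f^\alpha)}_{C^\sigma(\overline\Omega)}\le\Lambda,\qquad \norm{\varphi}_{C^3(\overline\Omega)}\le\Lambda .
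\end{equation}
Then \eqref{bellman} has a unique classical solution $u$ (see Lemma \ref{lem:safonov}).

\begin{definition}[Monotone schemes]\label{def:scheme}
A \emph{monotone scheme of width $h$} consists of two disjoint finite sets $\Omega_h\subset\Omega$ and $\partial\Omega_h\subset\overline\Omega$, and of operators
\[
L_h^\alpha v(x)=\sum_{y\in\Omega_h\cup\partial\Omega_h}w^\alpha(x,y)\big(v(x)-v(y)\big)+c^\alpha(x)v(x),\qquad x\in\Omega_h .
\]
The weights $w^\alpha(x,y)$ are non-negative and vanish unless $0<|x-y|\le h$. Their moments $M_k^\alpha(x):=\frac1{k!}\sum_y w^\alpha(x,y)(y-x)^{\otimes k}$ satisfy
\begin{equation}\label{moments}
|M_1^\alpha(x)|\le\Lambda,\qquad \lambda I\le M_2^\alpha(x)\le\Lambda I .
\end{equation}
\end{definition}

The consistency of the scheme is measured by
\[
\delta:=\sup\big(|M_1^\alpha(x)-b^\alpha(x)|+|M_2^\alpha(x)-A^\alpha(x)|\big),\qquad
\kappa:=\sup|M_3^\alpha(x)|,
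\]
where the suprema are over all $\alpha$ and all $x\in\Omega_h$ with $\dist(x,\partial\Omega)>h$. By \eqref{moments}, we always have $\kappa\lesssim h$. Given any values on $\partial\Omega_h$, and for $h$ small, the discrete equation
\begin{equation}\label{scheme}
\sup_\alpha\,\big(L_h^\alpha u_h-f^\alpha\big)=0\quad\text{in }\Omega_h
\end{equation}
has a unique solution (see Lemma \ref{lem:W}). We put $\bb:=\max_{\partial\Omega_h}|u-u_h|$.

\begin{definition}[Adjoint solutions]\label{def:W}
A \emph{feedback} is any choice of a control $\alpha(x)$ for each $x\in\Omega_h$. It defines a linear operator $L_hv(x):=L_h^{\alpha(x)}v(x)$, with weights $w(x,y):=w^{\alpha(x)}(x,y)$. Let $L_h^*$ be the transpose of the matrix by which $L_h$ acts on functions vanishing on $\partial\Omega_h$. The \emph{adjoint solution} with pole $x_0\in\Omega_h$ is the function $W$ on $\Omega_h$ for which $L_h^*W=\mathbf 1_{\{x_0\}}$.
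\end{definition}

We can now state our theorem.

\begin{theorem}\label{th:main}
Assume \eqref{hyp}. There are $h_0>0$ and $C$, depending only on $n,\lambda,\Lambda,\sigma$ and $\Omega$, such that for every monotone scheme of width $h\le h_0$,
\begin{equation}\label{main}
\max_{\Omega_h}|u-u_h|\le \bb+C(\delta+\RR),\qquad
\RR:=\begin{cases}
h^\sigma, & 0<\sigma<1,\\
h+\kappa\log(1/h), & \sigma=1,\\
h^\sigma+\kappa, & 1<\sigma<2,\\
h^2\log(1/h)+\kappa, & \sigma=2.
\end{cases}
\end{equation}
Moreover, let $W$ be an adjoint solution for a feedback such that $f^{\alpha(x)}(x)-L_hu_h(x)\le h^2$ on $\Omega_h$. Then the error $E:=u-u_h$ satisfies
\begin{equation}\label{maingrad}
\sum_{x\in\Omega_h}W(x)\sum_y w(x,y)\,|E(y)-E(x)|^2\le C(\bb+\delta+\RR)^2 .
\end{equation}
\end{theorem}

Let us specialize to the standard schemes. By \cite{MW}, applied to $A^\alpha-\frac\lambda2I$, there are vectors $\nu_1,\dots,\nu_m\in\Z^n$, depending only on $n,\lambda,\Lambda$, the first $n$ of them being the coordinate vectors, such that
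\[
A^\alpha(x)=\sum_{k=1}^m a_k^\alpha(x)\,\nu_k\otimes\nu_k,\qquad a_k^\alpha\ge0,\qquad a^\alpha_1,\dots,a^\alpha_n\ge\lambda/2 .
\]
Take $\Omega_h=\Omega\cap\varepsilon\Z^n$, where $h=\varepsilon\max|\nu_k|$. Replace $(\nu_k\cdot\nabla)^2$ by the second difference with step $\varepsilon\nu_k$, and $\nabla$ by central differences. If an arm of the stencil meets $\partial\Omega$, shorten it so that it ends at the first boundary point, put $u_h=\varphi$ there, use the three-point formula with unequal arms \cite{SW}, and omit the drift at that node. We call this the \emph{central scheme}. It is monotone for small $h$, and it has $\bb=\delta=0$ and $\kappa\lesssim h^2$.

\begin{corollary}\label{cor}
Under \eqref{hyp}, the central scheme satisfies
\[
\max_{\Omega_h}|u-u_h|\le Ch^\sigma\quad\text{if }0<\sigma<2,\qquad
\max_{\Omega_h}|u-u_h|\le Ch^2\log(1/h)\quad\text{if }\sigma=2 .
\]
\end{corollary}

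\begin{remark}
Suppose that the drift is discretized by upwind differences, and that one simply puts $u_h=\varphi$ at the grid points whose stencil does not fit in $\Omega$. Then $\bb+\delta\lesssim h$ and $\kappa\lesssim h^2$, so that for Lipschitz coefficients Theorem \ref{th:main} gives the rate $h$. For $\sigma>1$ it gives the rate $h$ for every monotone scheme with $\bb+\delta\lesssim h$, including schemes on unstructured sets of nodes. No regularity of the weights $w^\alpha$, or of $u_h$, is used.
\end{remark}

\begin{remark}
The exponents in Corollary \ref{cor} are optimal, even for linear equations. Consider $-u''=f$ in $(0,1)$ with zero boundary values, $1/h\in\mathbb N$, and $f(x)=h^\sigma(1-\cos(2\pi x/h))$. The $C^\sigma$ norm of $f$ is bounded independently of $h$. Since $f$ vanishes on the grid, $u_h=0$, whereas $u(x)=\frac12h^\sigma x(1-x)+O(h^{\sigma+2})$. We do not know whether the logarithm is needed when $\sigma=2$. Our proof uses both uniform ellipticity and convexity, and says nothing about degenerate equations or Isaacs equations.
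\end{remark}

\begin{remark}
The argument is organized around the \emph{defect} of a control,
\begin{equation}\label{defect}
g^\alpha:=f^\alpha-L^\alpha u\ge0 .
\end{equation}
Here is the heuristic picture, for constant coefficients and data. If $P_s$ is an even approximate identity, then $L^\alpha(u-P_su)=P_sg^\alpha-g^\alpha$, while $u-P_su=O(s^2)$. Summing against $W$ shows that the average of the defect at scale $s$ exceeds the defect itself by only $O(s^2)$ in the weighted mean. On the other hand, $u$ solves the \emph{linear} equation $L^\alpha u=f^\alpha-g^\alpha$. Since $g^\alpha$ has a sign, its averages at the scales $s\ge h$ control the fourth differences of $u$. Each scale contributes $O(h^2)$.

Besides \cite{EHH}, we have drawn on the following ideas. The use of the adjoint of a linearized equation to obtain rates is Evans' adjoint method \cite{Ev2}, which was applied to a scheme for first order equations in \cite{CGT}. The sign of $P_sg^\alpha$ underlies Krylov's regularization in \cite{K2,K3}, and related sign conditions drive the proof of the Evans--Krylov theorem in \cite{CSi}. The treatment of the boundary layer by the discrete Green function goes back to \cite{BH}.
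\end{remark}

The remaining sections contain the following.
\begin{itemize}
\item Section \ref{sec:prelim} gives a variant of the Evans--Krylov estimate that tolerates large affine terms, and the properties of adjoint solutions that we need.
\item Section \ref{sec:pointwise} bounds the truncation error at a point by averages of the defect of any one control.
\item Section \ref{sec:weighted} estimates these averages in the weighted norm, and proves Theorem \ref{th:main}.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item The symbols $\lesssim$, $\approx$, $O(\cdot)$ and $C$ involve constants depending only on $n,\lambda,\Lambda,\sigma$ and $\Omega$. They never depend on the control, the feedback or the pole.
\item $B_s(x)$ is the open ball with center $x$ and radius $s$, and $d(x):=\dist(x,\partial\Omega)$.
\item $\fint$ is an average with respect to Lebesgue measure, $A:M:=\sum a_{ij}m_{ij}$, and $\eta_s:=s^{-n}\eta(\cdot/s)$.
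\item A \emph{scale} is a number $2^{-j}$, $j=0,1,2,\dots$. A sum such as $\sum_{s\ge r}$ is taken over the scales $s\in[r,1]$.
\item $[\,\cdot\,]_{\beta,B}$ is the H\"older seminorm on $B$. A \emph{cubic} is a polynomial of degree at most three.
\item For a function $F$ on $\Omega_h$, we write $\nW{F}:=\sum_{x\in\Omega_h}W(x)|F(x)|$.
\item For $k=1,2$, we put $\rho_k(r):=\sum_{s\ge r}(r/s)^ks^\sigma$. Summing the geometric series, we find
\begin{equation}\label{rho}
h^2\le \rho_2(h)\le\rho_2(h)+\kappa h^{-1}\rho_1(h)\lesssim\RR,\qquad s\,\rho_1(s)\lesssim s^\sigma .
\end{equation}
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Estimates for second derivatives}

We quote the following form of the Evans--Krylov theorem with H\"older coefficients. For the interior estimate, see also \cite{C}.

\begin{lemma}[\cite{Sa}]\label{lem:safonov}
There is $\beta_0=\beta_0(n,\lambda,\Lambda)\in(0,1)$ such that the following holds for $0<\beta<\beta_0$. Suppose that $\lambda I\le A^\alpha\le \Lambda I$, $c^\alpha\ge0$, and that the coefficients of the operators $L^\alpha$ are bounded in $C^{0,\beta}$, uniformly in $\alpha$.
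\begin{itemize}
\item[(i)] If $v\in C^{2,\beta}(\overline{B_{1/2}})$ solves $\sup_\alpha(L^\alpha v-F^\alpha)=0$, then
\[
\norm{v}_{C^{2,\beta}(B_{1/4})}\le C\big(\norm{v}_{L^\infty(B_{1/2})}+\sup_\alpha\norm{F^\alpha}_{C^{0,\beta}(B_{1/2})}\big).
\]
\item[(ii)] If the $f^\alpha$ are bounded in $C^{0,\beta}$, then \eqref{bellman} has a unique solution $u\in C^{2,\beta}(\overline\Omega)$, and $\norm{u}_{C^{2,\beta}(\overline\Omega)}\le C(\norm{\varphi}_{C^3}+\sup_\alpha\norm{f^\alpha}_{C^{0,\beta}})$.
\end{itemize}
The constants depend on $n,\lambda,\Lambda,\beta$ and the bound for the coefficients, and in (ii) also on $\Omega$.
\end{lemma}

We fix $\beta:=\frac12\min\{\beta_0,\sigma\}$, and we extend $u$ to $\R^n$ in such a way that $\norm{u}_{C^2(\R^n)}\lesssim1$.

Subtracting a cubic from $u$ adds to each $f^\alpha$ a term which is nearly affine, but which may be large. The next lemma shows that such terms do no harm.

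\begin{lemma}\label{lem:affine}
Let the operators $L^\alpha$ be as in Lemma \ref{lem:safonov}, and let $v\in C^{2,\beta}(\overline{B_1})$ solve
\[
\sup_\alpha\big(L^\alpha v-\ell^\alpha-\theta^\alpha\big)=0\quad\text{in }B_1,
\]
where the $\ell^\alpha$ are arbitrary affine functions. If $\norm{v}_{L^1(B_1)}\le N$ and $\norm{\theta^\alpha}_{C^{0,\beta}(B_1)}\le N$ for all $\alpha$, then $\norm{v}_{C^{2,\beta}(B_{1/2})}\le CN$.
\end{lemma}

\begin{proof}
We may assume $N>0$. Let $H:=N+\norm{v}_{C^2(B_1)}$, so that $|L^\alpha v-\theta^\alpha|\le C_0H$ in $B_1$. By the equation, the affine function $\ell^\alpha+C_0H$ is non-negative in $B_1$. Therefore
\[
|\nabla\ell^\alpha|\le 2\big(\ell^\alpha(z)+C_0H\big)\qquad\text{for every }z\in B_{1/2}.
\]
It follows that on $B_{1/2}$ the function $\min\{\ell^\alpha,2C_0H\}$ is bounded by $2C_0H$, and is either constant or Lipschitz with constant $6C_0H$. The equation still holds with this function in place of $\ell^\alpha$. Indeed, at a point where the two differ, the expression inside the supremum is at most $-C_0H$, both before and after the change. Lemma \ref{lem:safonov}(i) now gives
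\[
[D^2v]_{\beta,B_{1/4}}\le C\big(N+\norm{v}_{C^2(B_1)}\big).
\]

The rest is the absorption argument of \cite{Si}. For a ball $B_\varrho(z)\subset B_1$, apply the last inequality to $\varrho^{-2}v(z+\varrho\,\cdot)$, and interpolate the $C^2$ norm between $C^{2,\beta}$ and $L^1$. With $k:=n+2+\beta$, we obtain for every $\epsilon>0$
\begin{equation}\label{absorb}
\varrho^k[D^2v]_{\beta,B_{\varrho/4}(z)}\le\epsilon\,\varrho^k[D^2v]_{\beta,B_\varrho(z)}+C_\epsilon N .
\end{equation}
Let $S<\infty$ be the supremum of $\varrho^k[D^2v]_{\beta,B_\varrho(z)}$ over the balls with $B_{2\varrho}(z)\subset B_1$. For such a ball, chaining along segments bounds $[D^2v]_{\beta,B_\varrho(z)}$ by a constant times the supremum of $[D^2v]_{\beta,B_{\varrho/8}(z')}$ over $z'\in B_\varrho(z)$. The balls $B_{\varrho/2}(z')$ are admissible in the definition of $S$. Using \eqref{absorb} for them, we get $S\le C\epsilon S+CC_\epsilon N$. Hence $S\le CN$, and one more interpolation finishes the proof.
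\end{proof}

\subsection{Adjoint solutions}

Taylor's formula and \eqref{moments} show that $|L_h^\alpha v|\lesssim\norm{v}_{C^2(\R^n)}$ on $\Omega_h$. At nodes with $d(x)>h$ they also give
\begin{equation}\label{taylor}
|(L_h^\alpha-L^\alpha)v(x)|\lesssim\delta\big(|\nabla v(x)|+|D^2v(x)|\big)+\kappa|D^3v(x)|+h^2\sup_{B_h(x)}|D^4v| .
\end{equation}

\begin{lemma}\label{lem:W}
If $h$ is small enough, then \eqref{scheme} is uniquely solvable. For every feedback and every pole $x_0$, the adjoint solution exists, is unique, and satisfies $W\ge0$ and $\nW{1}\lesssim1$. Moreover, there are $\pi(y)\ge0$ with $\sum\pi(y)\le1$ such that, for every function $v$ on $\Omega_h\cup\partial\Omega_h$,
\begin{equation}\label{green}
\sum_{x\in\Omega_h}W(x)\,L_hv(x)=v(x_0)-\sum_{y\in\partial\Omega_h}\pi(y)v(y),
\end{equation}
and
\begin{equation}\label{energy}
\sum_{x\in\Omega_h}W(x)\sum_yw(x,y)|v(y)-v(x)|^2\le2\sum_{x\in\Omega_h}W(x)\,v(x)L_hv(x)+\max_{\partial\Omega_h}v^2 .
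\end{equation}
\end{lemma}

Inequality \eqref{energy} is the discrete counterpart of the identity $\int vLv\,W=\int A\nabla v\cdot\nabla v\,W$ on which \cite{EHH} rests.

\begin{proof}
We may assume that $\Omega\subset\{0<x_1<D\}$. Let $\Phi_0:=1+e^{\mu D}-e^{\mu x_1}$, so that $\Phi_0\ge1$ on $\overline\Omega$. By \eqref{moments},
\[
L_h^\alpha\Phi_0\ge e^{\mu x_1}\big(\lambda\mu^2e^{-\mu h}-\Lambda\mu\big)\ge1,
\]
provided that $\mu$ is large and $\mu h\le1$.

Suppose that $L_hv\ge0$ on $\Omega_h$ and $v\ge0$ on $\partial\Omega_h$. If $\min v/\Phi_0=-m<0$, then $v+m\Phi_0$ is non-negative and vanishes at some $x\in\Omega_h$. This gives $L_h(v+m\Phi_0)(x)\le0$, a contradiction. Thus $v\ge0$. Consequently the matrix in Definition \ref{def:W} has a non-negative inverse, and $W$ is one of the rows of the inverse. Formula \eqref{green} follows, with $\pi(y):=\sum_xW(x)w(x,y)$. Taking $v=1$ gives $\sum\pi\le1$, and taking $v=\Phi_0$ gives $\nW{1}\le\Phi_0(x_0)$. To get \eqref{energy}, apply \eqref{green} to $v^2$ and use
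\[
L_h(v^2)(x)=2v(x)L_hv(x)-\sum_yw(x,y)|v(y)-v(x)|^2-c^{\alpha(x)}(x)\,v(x)^2 .
\]

Finally, there are finitely many nodes, so \eqref{moments} bounds the weights uniformly in $\alpha$. For small $\theta>0$, the map $v\mapsto v-\theta\sup_\alpha(L_h^\alpha v-f^\alpha)$ on $\Omega_h$, with the values on $\partial\Omega_h$ held fixed, is therefore order preserving. Since $L_h^\alpha\Phi_0\ge1$, it is a contraction in the norm $\max|v|/\Phi_0$. Its fixed point is $u_h$.
\end{proof}

\begin{lemma}\label{lem:layer}
For $s\ge h$, we have $m(s):=\sum_{x\in\Omega_h,\ d(x)\le s}W(x)\lesssim s^2$.
\end{lemma}

\begin{proof}
Choose $s_0\approx1$ so that the signed distance $\tilde d$ to $\partial\Omega$, positive in $\Omega$, has bounded $C^2$ norm on $\{d\le 5s_0\}$. Let $h\le s\le s_0$. Take a concave function $\Theta\in C^2(\R)$ with $\Theta''=-1$ on $[-1,2]$ and $\Theta=0$ on $[3,\infty)$, and set $\Phi:=s^2\Theta(\tilde d/s)$. On the set $\{\tilde d\ge-s\}$, which contains the ball $\overline{B_h(x)}$ for each $x\in\Omega_h$, we have
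\[
|\Phi|\lesssim s^2,\qquad|\nabla\Phi|\lesssim s,\qquad D^2\Phi=\Theta''(\tilde d/s)\,\nabla\tilde d\otimes\nabla\tilde d+O(s).
\]
Taylor's formula and \eqref{moments} give $L_h\Phi(x)\ge\lambda-Cs$ if $d(x)\le s$, and $L_h\Phi(x)\ge-Cs$ if $d(x)\le4s$. At the other nodes, $L_h\Phi=0$. By \eqref{green},
\[
m(s)\lesssim s^2+s\,m(4s).
\]
This is trivially true for $s>s_0$ as well, because $m\lesssim1$. Using it once we get $m(s)\lesssim s$, and using it again we get $m(s)\lesssim s^2$.
\end{proof}

\section{Pointwise estimates for the truncation error}\label{sec:pointwise}

Throughout this section we fix a point $x\in\Omega$ and a control $\alpha$, which need not be optimal at $x$. We drop $\alpha$ from the notation when no other control is involved. For a scale $s<d(x)$, put
\[
G_s:=\fint_{B_s(x)}g,\qquad
\omega_s:=\sup_{B_s(x)}|D^2u-D^2u(x)|,\qquad
e_s:=\min_{p\text{ cubic}}\ \sup_{B_s(x)}|D^2(u-p)|,
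\]
where $g$ is the defect \eqref{defect}. For $s\ge d(x)$, put $G_s=\omega_s=e_s:=1$. We further define
\begin{equation}\label{YZ}
Y_s:=G_s+s^\sigma+s\,\omega_s,\qquad Z^{(k)}_r:=\sum_{s\ge r}\Big(\frac rs\Big)^kY_s,\quad k=1,2 .
\end{equation}
All of these quantities are $\lesssim1$. It is clear that $Y_s\ge1$ if $s=1$ or $s\ge d(x)$, and that
\begin{equation}\label{Zmono}
Y_r\le Z_r^{(2)}\le Z_r^{(1)},\qquad (r/s)^kZ_s^{(k)}\le Z_r^{(k)}\quad\text{for }s\ge r .
\end{equation}
For $x\in\Omega_h$, the \emph{truncation error} is $\tau(x):=(L_h-L)u(x)$. The purpose of this section is to establish the following bounds.

\begin{theorem}\label{th:pointwise}
For every scale $s$,
\begin{equation}\label{eomega}
e_s\lesssim Z_s^{(2)},\qquad\omega_s\lesssim Z_s^{(1)} .
\end{equation}
If $x\in\Omega_h$, and $r$ is a scale with $2h\le r\le1/4$ and $4r<d(x)$, then
\begin{equation}\label{taubound}
|\tau(x)|\lesssim\delta+\Big(\frac hr\Big)^\beta Z_r^{(2)}+\frac\kappa r\,Z_r^{(1)} .
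\end{equation}
\end{theorem}

\subsection{Freezing the coefficients}

Let $A_0:=A(x)$, and let $q$ be the Taylor polynomial of $u$ of order two at $x$. For a function $F$ on $B_s(x)$, put
\[
|F|_s:=\sup_{B_s(x)}|F|+s^\beta[F]_{\beta,B_s(x)} .
\]
If $F$ is bounded in $C^\sigma$, then there is an affine function $TF$, independent of $s$, such that
\begin{equation}\label{TF}
TF(x)=F(x),\qquad|F-TF|_s\lesssim s^\sigma .
\end{equation}
Indeed, we take the constant $F(x)$ if $\sigma\le1$, and the Taylor polynomial of order one if $\sigma>1$.

\begin{lemma}\label{lem:freeze}
There is an affine function $\ell$, with $\ell(x)=f(x)+b(x)\cdot\nabla u(x)-c(x)u(x)$, such that for every scale $s<d(x)$,
\begin{equation}\label{freeze}
A_0:D^2u+\ell=g+O(s^\sigma+s\,\omega_s)\quad\text{in }B_s(x).
\end{equation}
In particular, $\fint_{B_s(x)}|A_0:D^2u+\ell|\lesssim Y_s$.
\end{lemma}

\begin{proof}
Write $g=(f-Lq)-L(u-q)$. In $B_s(x)$ we have $|D^j(u-q)|\lesssim s^{2-j}\omega_s$ for $j\le2$, and so
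\[
-L(u-q)=A_0:D^2u-A_0:D^2u(x)+O\big(s^{\min\{\sigma,1\}}\omega_s\big).
\]
The error here is $O(s^\sigma+s\,\omega_s)$. The function $f-Lq$ is bounded in $C^\sigma$, so by \eqref{TF} we may take $\ell:=T(f-Lq)-A_0:D^2u(x)$. The last assertion holds because $g\ge0$.
\end{proof}

\subsection{Approximation by cubics}

\begin{lemma}\label{lem:cubic}
Let $r\le1/4$ be a scale with $4r<d(x)$. Then there is a cubic $p$ such that
\begin{equation}\label{cubic}
|D^2(u-p)|_{r/2}\lesssim Z_r^{(2)},\qquad r|D^3p|\lesssim Z_r^{(2)}+\omega_r .
\end{equation}
\end{lemma}

\begin{proof}
We abbreviate $Z:=Z_r^{(2)}$. The first step uses only the linear equation \eqref{freeze}.

\begin{claim}\label{claim:L1}
There is a cubic $p$ with $\fint_{B_r(x)}|u-p|\lesssim r^2Z$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix a smooth non-increasing function $\Psi$ on $\R$ with $\Psi(0)>0$, vanishing on $[1/(4\Lambda),\infty)$. Define
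\[
\psi(y):=\gamma\,\Psi\big(\tfrac12A_0^{-1}y\cdot y\big),\qquad\phi(y):=-\gamma\,\Psi'\big(\tfrac12A_0^{-1}y\cdot y\big),
\]
where $\gamma\approx1$ is chosen so that $\int\phi=1$. These functions are even and supported in $B_1(0)$, and their derivatives are bounded uniformly in $A_0$. Since $A_0\nabla\psi=-y\phi$, we have $A_0:D^2\psi=-\div(y\phi)$. This says that $\partial_t\phi_t=t\,A_0:D^2\psi_t$. Hence
\begin{equation}\label{reproducing}
u*\phi_{t_1}=u*\phi_{t_2}-\int_{t_1}^{t_2}\psi_t*(A_0:D^2u)\,t\,dt,\qquad0\le t_1<t_2,
\end{equation}
where $u*\phi_0$ means $u$.

Let $R$ be the largest scale with $R\le1/2$ and $2R<d(x)$. Then $R\ge2r$. Either $2R=1$, or $4R$ is a scale which is at least $d(x)$. In both cases $(r/R)^2\lesssim Z$.

Let $z\in B_r(x)$, let $s$ be a scale with $2r\le s\le R$, and let $s/2\le t\le s$. Since $D^4\psi_t$ annihilates $\ell$, and $B_t(z)\subset B_{2s}(x)$, Lemma \ref{lem:freeze} gives
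\[
|D^4\psi_t*(A_0:D^2u)(z)|\lesssim s^{-4}Y_{2s} .
\]
Also $|D^4(u*\phi_R)|\lesssim R^{-2}$, because $D^2u$ is bounded. Differentiating \eqref{reproducing} with $t_1=r$ and $t_2=R$, we obtain
\[
r^2\sup_{B_r(x)}|D^4(u*\phi_r)|\lesssim\Big(\frac rR\Big)^2+\sum_{2r\le s\le R}\Big(\frac rs\Big)^2Y_{2s}\lesssim Z .
\]
Thus, on $B_r(x)$, the function $u*\phi_r$ differs from its Taylor polynomial of order three by $O(r^2Z)$. Next, \eqref{reproducing} with $t_1=0$ and $t_2=r$ gives
\[
u-u*\phi_r=\frac{r^2}2\Big(\int\psi\Big)\,\ell-\int_0^r\psi_t*(A_0:D^2u+\ell)\,t\,dt .
\]
The first term on the right is affine. By Fubini's theorem and Lemma \ref{lem:freeze}, the average over $B_r(x)$ of the absolute value of the second is $\lesssim r^2Y_{2r}\lesssim r^2Z$.
\end{proof}

Since $|u-q|\lesssim r^2\omega_r$ in $B_r(x)$, the claim and the equivalence of norms on cubics yield
\[
|D^j(p-q)(x)|\lesssim r^{2-j}(Z+\omega_r),\qquad0\le j\le3 .
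\]
This contains the second bound in \eqref{cubic}. It also allows us to write $p=p_2+p_3$, where $p_2$ is a quadratic polynomial with bounded coefficients, and $p_3$ is homogeneous of degree three in $z-x$.

We now use the nonlinear equation. The function $v:=u-p$ solves
\[
\sup_{\alpha'}\big(L^{\alpha'}v-F^{\alpha'}\big)=0,\qquad F^{\alpha'}:=f^{\alpha'}-L^{\alpha'}p .
\]
For every control $\alpha'$, the function $f^{\alpha'}-L^{\alpha'}p_2$ is bounded in $C^\sigma$, the function $A^{\alpha'}(x):D^2p_3$ is affine, and
\[
\big|L^{\alpha'}p_3+A^{\alpha'}(x):D^2p_3\big|_r\lesssim r^{\min\{\sigma,1\}}\,r|D^3p|\lesssim r^{\min\{\sigma,1\}}(Z+\omega_r)\lesssim Z .
\]
In the last step we used $r^{\min\{\sigma,1\}}\omega_r\lesssim Y_r\le Z$. By \eqref{TF}, and since $r^\sigma\le Z$, each $F^{\alpha'}$ is therefore the sum of an affine function and a function $\theta^{\alpha'}$ with $|\theta^{\alpha'}|_r\lesssim Z$. In view of Claim \ref{claim:L1}, Lemma \ref{lem:affine} applies to $r^{-2}v(x+r\,\cdot)$ with $N\approx Z$. This gives the first bound in \eqref{cubic}.
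\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pointwise}]
If $s\le1/8$ and $8s<d(x)$, then Lemma \ref{lem:cubic} and \eqref{Zmono} give $e_s\lesssim Z^{(2)}_{2s}\le4Z_s^{(2)}$. Otherwise $Z_s^{(2)}\gtrsim1$, and there is nothing to prove.

To bound $\omega_s$, we may assume that $s<d(x)$. We use the argument behind Marchaud's inequality. Let $R$ be the largest scale below $d(x)$, and for $s\le t\le R$ let $p^t$ be a cubic attaining the minimum in $e_t$. The Hessian of a cubic is affine, so that
\[
|D^3p^{t/2}-D^3p^{t}|\lesssim e_t/t\quad(2s\le t\le R),\qquad|D^3p^R|\lesssim1/R .
\]
Either $R=1$ or $e_{2R}=1$. Therefore
\[
\omega_s\lesssim e_s+s|D^3p^s|\lesssim s+\sum_{t\ge s}\frac st\,e_t\lesssim s+\sum_{t\ge s}\frac st\sum_{t'\ge t}\Big(\frac t{t'}\Big)^2Y_{t'}\lesssim Z_s^{(1)} .
\]
This proves \eqref{eomega}.

For \eqref{taubound}, let $p$ and $p_3$ be as in Lemma \ref{lem:cubic} and its proof. Then $u-q-p_3$ is the remainder in the Taylor expansion of $u-p$ of order two at $x$. By \eqref{cubic},
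\[
|(u-q-p_3)(y)|\lesssim|y-x|^2(h/r)^\beta Z_r^{(2)}\qquad\text{for }|y-x|\le h .
\]
By \eqref{moments}, this part contributes $O((h/r)^\beta Z_r^{(2)})$ to $L_hu(x)$, and it contributes nothing to $Lu(x)$. By \eqref{taylor}, the polynomial $q+p_3$ contributes $O(\delta+\kappa|D^3p|)$ to $\tau(x)$. Finally, $r|D^3p|\lesssim Z_r^{(1)}$ by \eqref{cubic} and \eqref{eomega}.
\end{proof}

\section{The weighted estimate}\label{sec:weighted}

Fix a feedback and a pole, and let $W$ be the adjoint solution. We regard $g$, $\tau$, $G_s$, $Y_s$ and $Z_s^{(k)}$ as functions on $\Omega_h$, using the control $\alpha(x)$ at the node $x$. Note that the control is kept equal to $\alpha(x)$ in the average that defines $G_s(x)$. The core of the paper is the following bound.

\begin{theorem}\label{th:weighted}
For $h$ small enough, and for every feedback and every pole,
\begin{equation}\label{weighted}
\nW{\tau}\le\tfrac12\nW{g}+C(\delta+\RR).
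\end{equation}
\end{theorem}

\subsection{Reduction to the weighted estimate}

Let us first deduce Theorem \ref{th:main} from \eqref{weighted}. Put $g_h^\alpha:=f^\alpha-L_h^\alpha u_h$. At each node, both $g^\alpha$ and $g_h^\alpha$ are non-negative, and both have infimum zero over $\alpha$. For any feedback, the error $E=u-u_h$ satisfies
\begin{equation}\label{erroreq}
L_hE=g_h-g+\tau .
\end{equation}
Fix $x_0\in\Omega_h$, and use it as the pole.

First choose a feedback with $g\le h^2$ on $\Omega_h$, so that $\nW{g}\lesssim h^2\lesssim\RR$. By \eqref{green}, \eqref{erroreq} and \eqref{weighted},
\[
E(x_0)\ge-\bb-\nW{g}-\nW{\tau}\ge-\bb-C(\delta+\RR).
\]
Next choose a feedback with $g_h\le h^2$ on $\Omega_h$. We have no a priori smallness of $g$ for this feedback, but $g$ enters \eqref{erroreq} with the favorable sign:
\[
E(x_0)\le\bb+Ch^2-\nW{g}+\nW{\tau}\le\bb+C(\delta+\RR)-\tfrac12\nW{g}.
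\]
These two inequalities prove \eqref{main}. Together they also show that, for the second feedback, $\nW{g}\lesssim\bb+\delta+\RR$. By \eqref{weighted} and \eqref{erroreq}, the same bound then holds for $\nW{L_hE}$. Applying the energy inequality \eqref{energy} to $E$, and using \eqref{main}, we obtain \eqref{maingrad}.

It remains to prove Theorem \ref{th:weighted}. We write
\[
\Gamma:=\nW{g}+\nW{\tau}+\delta,\qquad N^{(k)}_s:=\big\lVert Z_s^{(k)}\big\rVert_{L^1_W},\quad k=1,2 .
\]
These numbers are finite, and $N_s^{(k)}\lesssim1$.

\subsection{The defect at one scale}

\begin{lemma}\label{lem:onescale}
For every scale $s\ge h$,
\begin{equation}\label{onescale}
\nW{Y_s}\lesssim\Gamma+s^\sigma+\Big(s+\frac\kappa s\Big)N_s^{(1)}+\Big(\frac hs\Big)^2N_s^{(2)} .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eomega} we need only estimate $\nW{G_s}$, and we may assume that $t:=4s\le1$. Let $P_tv:=\eta_t*v$, where $\eta\ge0$ is smooth, even, supported in $B_{1/2}(0)$, positive on $\overline{B_{1/4}(0)}$, and has integral one.

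Consider a node $x$ with $d(x)>t$, and freeze the control $\alpha=\alpha(x)$. Since $\eta$ is even,
\[
|P_tu(x)-u(x)|\lesssim t^2,\qquad|\nabla P_tu(x)-\nabla u(x)|\lesssim t\,\omega_t,\qquad P_t\ell(x)=\ell(x),
\]
where $\ell$ is the function in Lemma \ref{lem:freeze}. Averaging \eqref{freeze} with the kernel $\eta_t$, we obtain
\[
P_tg^\alpha(x)=f^\alpha(x)-L^\alpha P_tu(x)+O(t^\sigma+t\,\omega_t).
\]
By the definitions of $g$ and $\tau$, we have at $x$ the identity
\[
f^\alpha-L^\alpha P_tu=L_h(I-P_t)u+g-\tau+(L_h^\alpha-L^\alpha)P_tu .
\]
Now $|D^3P_tu(x)|\lesssim\omega_t/t$. Since $h\le t/4$, we also have $|D^4P_tu|\lesssim e_t/t^2$ in $B_h(x)$, as one sees by subtracting a cubic from $u$. We insert these bounds in \eqref{taylor}. Since $g^\alpha\ge0$, we have $G_s(x)\le CP_tg^\alpha(x)$, and we conclude that
\begin{equation}\label{Gpoint}
\frac1CG_s\le L_h(I-P_t)u+g+|\tau|+C\Big(\delta+t^\sigma+\Big(t+\frac\kappa t\Big)\omega_t+\Big(\frac ht\Big)^2e_t\Big)
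\end{equation}
at every node with $d(x)>t$. At the other nodes, $G_s$ and $|L_h(I-P_t)u|$ are both $\lesssim1$. Thus \eqref{Gpoint} holds on all of $\Omega_h$ if we add $C\mathbf 1_{\{d\le t\}}$ to its right side.

Multiply by $W$ and sum. We cannot estimate the absolute value of the first term on the right, but because $W$ is an adjoint solution, \eqref{green} gives
\[
\sum_{x\in\Omega_h}W(x)\,L_h(I-P_t)u(x)\le2\norm{(I-P_t)u}_{L^\infty}\lesssim t^2 .
\]
The added term contributes $O(t^2)$, by Lemma \ref{lem:layer}. Finally, $t^2\lesssim s^\sigma$, while $\nW{\omega_t}\lesssim N_s^{(1)}$ and $\nW{e_t}\lesssim N_s^{(2)}$ by \eqref{eomega} and \eqref{Zmono}.
\end{proof}

\subsection{Summing over the scales}

\begin{lemma}\label{lem:sum}
There is $K_0\lesssim1$ such that, for every scale $r\ge K_0h$,
\begin{equation}\label{sum}
N_r^{(1)}\lesssim\Gamma+\rho_1(r),\qquad N_r^{(2)}\lesssim\Gamma+\rho_2(r)+\frac\kappa r\,\rho_1(r).
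\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{onescale} by $r/s$ and sum over $s\ge r$. Since $\kappa\lesssim h$ and $N_s^{(2)}\le N_s^{(1)}$, we get
\[
N_r^{(1)}\lesssim\Gamma+\rho_1(r)+\sum_{s\ge r}\Big(s+\frac hs\Big)\frac rs\,N_s^{(1)} .
\]
By \eqref{Zmono}, $(r/s)N_s^{(1)}\le N_r^{(1)}$. We use this for the terms carrying the factor $h/s$, and for those carrying the factor $s$ when $s\le s_1$. Here $s_1$ is a small constant. For $s>s_1$ we use $N_s^{(1)}\lesssim1$ instead. The result is
\[
N_r^{(1)}\le C\big(\Gamma+\rho_1(r)\big)+C\Big(s_1+\frac hr\Big)N_r^{(1)}+Cr\log(2/s_1).
\]
If $s_1$ is small and $K_0$ is large, the middle term can be absorbed. Since $r\le\rho_1(r)$, the first bound in \eqref{sum} follows.

Now multiply \eqref{onescale} by $(r/s)^2$ and sum over $s\ge r$. By the bound just proved and \eqref{rho}, we have $sN_s^{(1)}\lesssim\Gamma+s^\sigma$. By \eqref{Zmono},
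\[
\sum_{s\ge r}\Big(\frac rs\Big)^2\frac\kappa sN_s^{(1)}\lesssim\frac\kappa rN_r^{(1)},\qquad
\sum_{s\ge r}\Big(\frac rs\Big)^2\Big(\frac hs\Big)^2N_s^{(2)}\lesssim\Big(\frac hr\Big)^2N_r^{(2)} .
\]
Therefore
\[
N_r^{(2)}\lesssim\Gamma+\rho_2(r)+\frac\kappa rN_r^{(1)}+\Big(\frac hr\Big)^2N_r^{(2)} .
\]
Increasing $K_0$, we absorb the last term. The second bound in \eqref{sum} now follows from the first, because $\kappa/r\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weighted}]
Let $K\ge\max\{K_0,2\}$ be a constant to be chosen. Suppose that $h\le1/(8K)$, and let $r$ be the scale in $[Kh,2Kh)$. At the nodes with $d(x)>4r$ we use \eqref{taubound}. At the other nodes we use $|\tau|\lesssim1$ and Lemma \ref{lem:layer}. This gives
\[
\nW{\tau}\lesssim\delta+r^2+\Big(\frac hr\Big)^\beta N_r^{(2)}+\frac\kappa rN_r^{(1)} .
\]
We have $\kappa/r\lesssim h/r\le K^{-\beta}$ and $r^2\le\rho_2(r)$. Hence, by Lemma \ref{lem:sum},
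\[
\nW{\tau}\le C_1K^{-\beta}\,\Gamma+C_1\Big(\delta+\rho_2(r)+\frac\kappa r\rho_1(r)\Big),
\]
where $C_1$ does not depend on $K$. Fix $K$ so that $C_1K^{-\beta}\le1/3$. Since $\rho_k(r)\le(r/h)^k\rho_k(h)$, the definition of $\Gamma$ and \eqref{rho} give
\[
\nW{\tau}\le\tfrac13\big(\nW{g}+\nW{\tau}\big)+C(\delta+\RR).
\]
This is equivalent to \eqref{weighted}. The proof of Theorem \ref{th:main} is complete.
\end{proof}

\end{document}
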